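# Crossing Number on Surfaces in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that decides in $2^{O(k)}\cdot n^{O(1)}$ steps whether an $n$-vertex graph can be drawn with at most $k$ crossings in the plane, or in any other fixed surface. To our knowledge, the best previous dependence on $k$ was $2^{O(k\log k)}$ in the plane and $2^{\mathrm{poly}(k)}$ in other surfaces. The algorithm performs dynamic programming on an embedded subgraph of the input. Its separators need not lie on few nooses, and the crossed edges may be anywhere. We show that the tables can nevertheless be bounded by counting non-crossing partitions, with a spanning tree taking the place of the nooses. The same running time holds under restrictions on the drawing, such as a bound on the number of crossings per edge.

## 1 Introduction

The crossing number of a graph, the least number of crossings in any of its drawings, is among the oldest measures of distance from planarity. Computing it is NP-hard [14], even for planar graphs with one extra edge [7] and for graphs of bounded pathwidth [18]. Grohe [16] proved that a drawing with at most $k$ crossings can be found in $f(k)\cdot n^2$ steps, and Kawarabayashi and Reed [20] made the dependence on $n$ linear. In both algorithms $f$ is enormous. The natural target is a *single-exponential* $f$, and this paper reaches it in every fixed surface.

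**Dynamic programming.** Many dynamic programming algorithms record how a partial solution pairs up or partitions the $k$ vertices of a separator, and so use tables of size $2^{\Theta(k\log k)}$. In planar graphs, Dorn, Penninkx, Bodlaender and Fomin [12] reduced this to $2^{O(k)}$ by placing each separator on a noose, so that only non-crossing structures occur. Rué, Sau and Thilikos [25] carried the method to surfaces of Euler genus $\gamma$, with tables of size $\gamma^{O(k)}k^{O(\gamma)}\gamma^{O(\gamma)}$. For connectivity problems, algebraic methods later gave single-exponential algorithms in all graphs [4, 10].

The crossing number has resisted both approaches. Its tables must describe how a partial solution can be embedded, which is more than how it is connected. Moreover, a graph with $k$ crossings may have genus $\Theta(k)$, and then the bound of [25] is $k^{O(k)}$. The crossed edges can also be paired in $k^{\Theta(k)}$ ways.

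Colin de Verdière and Magnard [9] obtained an algorithm running in $2^{\mathrm{poly}(k)}\cdot n^2$ steps. Colin de Verdière and Hliněný [8] obtained the same bound for surfaces and for many variants of the problem. In the plane, the fastest algorithm we know of is that of Lokshtanov, Panolan, Saurabh, Sharma, Xue and Zehavi [21], which takes $2^{O(k\log k)}\cdot n$ steps.

**Our results.** For every fixed surface $\Sigma$, we find a drawing in $\Sigma$ with at most $k$ crossings, or report that none exists, in $2^{O(k)}\cdot n^{O(1)}$ steps (Theorem 3.4). The algorithm is deterministic. It reduces the problem to polynomially many batches of $2^{O(k)}$ instances of size $O(k)$. By contrast, a reduction to one instance of polynomial size is unlikely to exist [17]. The result extends to drawings whose crossings must obey a monotone rule (Corollary 3.5). We improve the dependence on $k$ only: our polynomial factor is larger than that of [21].

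**Our techniques.** Iterative compression [23] provides a set $X$ of at most $k+1$ edges such that $G-X$ is embedded in $\Sigma$. We then proceed in three steps.

First, we reduce the treewidth to $O(k)$, branching into only $O(k)$ cases. We combine Baker's shifting technique [2] with the deletion of edges insulated by nested cycles, which goes back to Grohe [16] for this problem. The idea of thinning out layers that the solution avoids appears in the planarization algorithm of Jansen, Lokshtanov and Saurabh [19].

Second, we bound the tables. A partial solution is a set $F$ of edges that may be crossed. As in the work of Baste, Sau and Thilikos [3], the rest of the graph has an equivalent representative of size $O(k)$. Counting such representatives gives $k^{O(k)}$, because their boundary vertices are labelled. The main new idea is to fix one spanning tree and never delete its edges while forming the representative. Walking around this tree lists the labelled vertices in an order that does not depend on $F$. What remains of the representative is a non-crossing partition on the surface cut along the tree, and there are only $2^{O(k)}$ of these.

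Third, we do not pair up the crossed edges during the dynamic programming. We postpone this until the instance has size $O(k)$, and then enumerate unlabelled embeddable graphs instead of pairings.

**Organization of the paper.** Section 2 collects definitions and known tools, and Section 3 states the results. Section 4 proves two topological lemmata, and Section 5 studies layers of embedded graphs. The treewidth is reduced in Section 6 and the tables are bounded in Section 7. Section 8 presents the algorithm, and Section 9 lists open problems.

## 2 Preliminaries

**Graphs.** Input graphs are simple, but graphs built from them may have loops and parallel edges. For an edge set $F$, we write $V(F)$ for the set of its ends. The graph $G-F$ has the same vertices as $G$.

**Topological surfaces.** Throughout, $\Sigma$ is a fixed compact connected surface without boundary, and $g$ is its Euler genus. The plane is treated as the sphere. All hidden constants depend only on $\Sigma$. The space $H_1(\Sigma;\mathbb Z_2)$ has dimension $g$, and at most $g$ disjoint circles can be removed from $\Sigma$ without disconnecting it.

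Embeddings need not be cellular, and a *face* is a component of the complement of the embedded graph. An embedding in $\Sigma$ can be found in polynomial time if one exists [22]. We use the following special case of the enumeration in [25, Section 8].

**Proposition 2.1.** *Remove an open disc from $\Sigma$ and place $s$ points on the resulting boundary circle. Call a partition of the points non-crossing if its blocks lie in pairwise disjoint connected graphs drawn in the remaining surface. There are $2^{O(s)}$ non-crossing partitions.*

**Tree-like decompositions.** We use four standard facts about treewidth.

- **(T1)** Let $\mathrm{tw}(H)\le w$ and $W\subseteq V(H)$. Every tree decomposition of $H$ has a bag whose removal leaves components with at most $|W|/2$ vertices of $W$ each. Hence $H$ has a separation of order at most $w+1$ in which each side has at most $2|W|/3$ vertices of $W$ outside the separator. Also, for each integer $a\ge1$, some set of at most $a(w+1)$ vertices leaves components with at most $|W|/a$ vertices of $W$ each.
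- **(T2)** Suppose that, for every $W\subseteq V(H)$, some set of at most $s$ vertices leaves components with at most $|W|/2$ vertices of $W$ each. Then $\mathrm{tw}(H)=O(s)$.
- **(T3)** In $2^{O(w)}\cdot n$ steps one can find a tree decomposition of width at most $5w+4$ or conclude that the treewidth exceeds $w$ [5].
- **(T4)** A connected graph embedded in $\Sigma$, with a rooted spanning tree, has a tree decomposition in which each bag is the union of $O(1)$ tree paths ending at the root [13].

**Boundaried graphs.** Let $H$ and $H'$ contain a common vertex set $B$. They are *equivalent over $B$* if, for every graph $L$ meeting them only in $B$, the graph $H\cup L$ embeds in $\Sigma$ exactly when $H'\cup L$ does.

Embeddability in $\Sigma$ is characterized by finitely many forbidden minors. Let $h$ bound their numbers of vertices. For an ordered set $B$, the *folio* of $(H,B)$ lists all minors of $H$ with at most $|B|+h$ vertices, each with the information of which branch set, if any, contains each vertex of $B$. A model of a forbidden minor in $H\cup L$ restricts to such a minor of $H$. Therefore graphs with equal folios are equivalent over $B$. For bounded $|B|$ there are $O(1)$ folios, and they can be computed in polynomial time [24].

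## 3 Crossing patterns

Let $F\subseteq E(G)$. A *pattern on $F$ with $j$ crossings* is a graph $P$ obtained from $(V(F),F)$ by inserting $2j$ new vertices in its edges and identifying them in pairs. We remember which edges of $P$ come from which edge of $F$, and we put $G^P=(G-F)\cup P$. A *sub-pattern* is obtained by omitting some of the pairs.

A drawing of $G$ in which only edges of $F$ are crossed defines a pattern $P$ on $F$ and an embedding of $G^P$. Conversely, an embedding of $G^P$ gives a drawing of $G$ whose pattern is a sub-pattern of $P$, since two edges that merely touch can be pulled apart.

We assume $k\ge 1$. A *compression instance* is a triple $(G,k,X)$, where $X\subseteq E(G)$ and $|X|\le k+1$, together with an embedding of $M=G-X$ in $\Sigma$. The vertices of $T_0=V(X)$ are its *terminals*.

**Theorem 3.1.** *Given a compression instance, one can compute in $2^{O(k)}\cdot n^{O(1)}$ steps a list of $O(k)$ pairs $(G',U)$, where $G'$ is a spanning subgraph of $G$ containing $X$ and $U\subseteq E(M)$, with the following properties.*

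1. *For each pair, $\mathrm{tw}(G'-X)=O(k)$.*
2. *For each pair, if $G'$ has a drawing in $\Sigma$ with at most $k$ crossings, none on an edge of $U$, then $G$ has a drawing whose pattern is a sub-pattern of it.*
3. *For every drawing of $G$ in $\Sigma$ with at most $k$ crossings, there is a pair such that no edge of $U$ is crossed.*

Let $H$ be a graph and $T\subseteq V(H)$. Two edge sets $F,F'$ of $H$ are *$T$-interchangeable* if there is a bijection $\pi:T\cup V(F)\to T\cup V(F')$ such that

- $\pi$ fixes every vertex of $T$ and maps $F$ onto $F'$, and
- $H-F$ and $H-F'$ are equivalent over these boundaries, when each $v$ is matched with $\pi(v)$.

**Theorem 3.2.** *Let $H$ be an $n$-vertex simple graph embedded in $\Sigma$, let $T\subseteq V(H)$, and let $m\ge\max\{|T|,1\}$. To each $F\subseteq E(H)$ with $|F|\le m$ one can assign a code, computable in $2^{O(m)}\cdot n^{O(1)}$ steps, so that the following hold.*

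1. *Only $2^{O(m)}$ different codes occur.*
2. *Sets with the same code are $T$-interchangeable.*

*Within the same time one can compute a graph with $O(m)$ vertices and edges that is equivalent to $H-F$ over $T\cup V(F)$.*

No assumption is made on the position of $T$ in the surface. The third ingredient is proved in Section 8.

**Lemma 3.3.** *Let $(G,k,X)$ be a compression instance and let $F\subseteq E(G)\setminus X$ with $|F|\le2k$. In $2^{O(k)}\cdot n^{O(1)}$ steps one can find a pattern $P$ on $F\cup X$ with at most $k$ crossings such that $G^P$ embeds in $\Sigma$, or conclude that there is none.*

Together these statements give our main result.

**Theorem 3.4.** *For every fixed surface $\Sigma$ there is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k$, finds a drawing of $G$ in $\Sigma$ with at most $k$ crossings, or reports that none exists, in $2^{O(k)}\cdot n^{O(1)}$ steps.*

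Suppose now that the edges are coloured with a fixed number of colours. A *rule* is a property of coloured patterns that is invariant under isomorphism, ignores uncrossed edges, and is inherited by sub-patterns. We also require that it can be tested in $2^{O(k)}$ steps on patterns with at most $k$ crossings. Examples are that each edge is crossed at most $b$ times, that no $b$ edges cross pairwise, and that certain pairs of colours do not cross.

**Corollary 3.5.** *Theorem 3.4 also holds for drawings that must obey a given rule.*

## 4 Two topological lemmata

An *$r$-nest* in an embedded graph is a sequence of pairwise disjoint cycles $C_1,\dots,C_r$ bounding closed discs $\Delta_1\supset\dots\supset\Delta_r$. We call $\Delta_1$ the *disc* of the nest.

**Lemma 4.1.** *There is a constant $c$ with the following property. Given a graph $D$ embedded in $\Sigma$ and integers $r,m\ge1$, one can find in $2^{O(r\sqrt m)}\cdot n^{O(1)}$ steps either a tree decomposition of $D$ of width at most $cr\sqrt m$, or $m$ $r$-nests of $D$ with pairwise disjoint discs.*

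**Proof:** Apply (T3). If it gives no decomposition, then $D$ has a grid minor whose side is linear in the treewidth bound, and such a minor can be found in polynomial time [11]. Contract its branch sets in the surface.

By a theorem of Geelen, Richter and Salazar [15], every $q\times q$ grid embedded in $\Sigma$ has a subgrid of side $\Omega(q)$ that is drawn in a closed disc bounded by its perimeter. We find one by trying all subgrids. For large $c$ it contains $m$ disjoint $2r\times2r$ subgrids. Their concentric cycles lift to the required nests of $D$. □

The next lemma lets us restore an edge that lies deep inside a nest.

**Lemma 4.2.** *Let $K$ be a subgraph of $H$ that is embedded in a closed disc $\Delta$, and let $C_1,\dots,C_{2s+1}$ be a nest of $K$ with disc $\Delta$. Suppose that every edge of $H$ incident with a vertex of $K-V(C_1)$ belongs to $K$. For $1\le j\le s$, call the part of $K$ in the closed annulus between $C_{2j-1}$ and $C_{2j}$ a ring. Let $e$ be an edge of $C_{2s+1}$.*

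*If $H-e$ has a drawing in $\Sigma$ in which at least $g+1$ rings have no crossed edge, then $H$ has a drawing in $\Sigma$ whose pattern is a sub-pattern of it.*

**Proof:** Consider a ring with no crossed edge, with outer cycle $C'$ and inner cycle $C$. Let $O$ be the component of $H-V(C)$ containing $C'$, and call the edges between $C$ and $O$ *spokes*. The spokes lie in the ring. The end of each spoke in $O$ is joined to $C'$ by a path in the ring that avoids $C$.

Call the ring *twisted* if, in the given drawing, $C$ is one-sided or has spokes on both of its sides. In the first case, $C$ has self-intersection number $1$ modulo $2$. In the second case, take two spokes on opposite sides. Join their outer ends within the ring avoiding $C$, and join their inner ends along $C$. The resulting cycle has intersection number $1$ with $C$.

Uncrossed rings are pairwise disjoint in the drawing. So the intersection matrix of all these cycles is block diagonal, with a nonzero block for each twisted ring. Its rank is at most $\dim H_1(\Sigma;\mathbb Z_2)=g$. Hence some uncrossed ring is not twisted, and we fix it.

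Let $N$ be the subgraph of $K$ induced by the vertices that lie strictly inside $C'$ and do not belong to $O$. It contains $C$ and $e$, and the spokes are the only edges of $H$ leaving it. Since $O$ is connected and surrounds $N$, the inner ends of the spokes lie on the outer face of $N$, in the cyclic order given by $C$.

Erase $N$ from the drawing, except for $C$. A thin annulus around $C$ now meets the drawing only in $C$ and in the final parts of the spokes, which all enter through the same boundary circle. Remove a small disc from an inner face of the plane drawing of $N$, and place the result in this annulus with the outer face towards the spokes. The spokes can be reattached without crossings, because the cyclic orders agree. This draws $H$ and creates no crossing. □

## 5 Layers

Let $M_0$ be a connected graph embedded in $\Sigma$. Choose a vertex $v_0$ and put $L_0=\{v_0\}$. Let $L_{i+1}$ consist of the vertices outside $L_0\cup\dots\cup L_i$ that share a face with a vertex of $L_i$. Every edge joins vertices of equal or consecutive sets $L_i$. We write $L_{\ge i}$ and $L_{<i}$ for the obvious unions.

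A *node of level $i$* is the vertex set $Q$ of a component of $M_0[L_{\ge i}]$. Its *layer* is the nonempty set $V_Q=Q\cap L_i$, and its *children* are the components of $M_0[Q\setminus V_Q]$. The nodes form a rooted tree, and their layers partition $V(M_0)$. All neighbours of $Q$ outside $Q$ lie in the layer of its parent, and they are adjacent only to vertices of $V_Q$ within $Q$. Put $p=g+1$.

**Lemma 5.1.** *For every node $Q$, the graph $M_0[V_Q]$ has at most $p$ components.*

**Proof:** Let $Q$ have level $i\ge1$. Let $\Omega\subseteq\Sigma$ be the union of $L_{<i}$ and all edges and faces incident with it. This set is open, connected, and disjoint from $M_0[Q]$.

Take a thin neighbourhood of $M_0[Q]$. Each of its boundary circles runs along a closed walk in $M_0[Q]$ and crosses only edges with an end in $L_{i-1}$. So each circle is contained in $\Omega$ or disjoint from it. The set $V_Q$ consists exactly of the vertices on the walks whose circles lie in $\Omega$.

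If there are $s$ such circles, then removing $s-1$ of them leaves $\Sigma$ connected: both $\Omega$ and the neighbourhood are connected, and they still meet across the last circle. Hence $s\le g+1$. □

**Lemma 5.2.** *Let $i\ge0$, $\lambda\ge1$ and $W\subseteq L_{\ge i}$. There are $O(\lambda)$ vertices and $O(1)$ nodes of level $i+\lambda$ whose removal from $M_0[L_{\ge i}]$ leaves components with at most $|W|/2$ vertices of $W$ each.*

**Proof:** Add a vertex in each face and join it to the vertices incident with that face. Contract $L_{<i}$, together with the adjacent face vertices, to a root. If $i=0$, use $v_0$ as the root. Contract each node of level $i+\lambda$, and delete the face vertices that had no neighbour in $L_{<i+\lambda}$.

The resulting graph is embedded in $\Sigma$. Each vertex of $L_j$ shares a face with a vertex of $L_{j-1}$, so there is a spanning tree of depth $O(\lambda)$ in which the contracted nodes are leaves. By (T4), there is a tree decomposition whose bags have $O(\lambda)$ vertices, only $O(1)$ of which are contracted nodes. Weight each vertex by the number of vertices of $W$ it represents, and take a balanced bag as in (T1). □

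## 6 Reducing the treewidth

Fix a compression instance. We apply Section 5 to each component of $M$ separately, ignoring the drawings of the other components. Let $\varphi$ be the forest formed by a spanning forest of $M[V_Q]$ for each node $Q$. We shall never delete an edge of $\varphi$.

With $c$ as in Lemma 4.1, define
$$r_0=2g+3,\qquad r_1=4k+2g+3,$$
$$w_j=\lceil c\,r_j\sqrt{p+2}\,\rceil,\qquad d_j=3p(w_j+1)+2\qquad(j=0,1),$$
$$\ell=d_0(2|T_0|+2k)+1.$$
Thus $d_0=O(1)$, while $d_1$ and $\ell$ are $O(k)$.

A node is *anchored* if it contains a terminal. An anchored node $Q$ is *regular* if some descendant $Q^\downarrow$, exactly $d_0$ levels below it, contains all terminals of $Q$. In that case $Q\setminus Q^\downarrow$ is the *band* of $Q$.

> **Algorithm 1.** For each residue $\rho$ modulo $\ell$ such that all anchored nodes of level congruent to $\rho$ are regular, do the following.
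>
> 1. *Select* all anchored nodes of level congruent to $\rho$. Let $U$ be the set of edges of $M$ with both ends in the band of a selected node. Put $M'=M$.
> 2. For each selected $Q$, define a *zone of type 0* by $I=Q\setminus(V_Q\cup Q^\downarrow)$. For each unanchored $Q$, define a *zone of type 1* by $I=Q\setminus V_Q$, and put $Q^\downarrow=\emptyset$.
> 3. For each zone $I$, of type $j$ say, apply Lemma 4.1 to $M'[I]$ with $r=r_j$ and $m=p+2$. If it returns nests, choose one whose disc avoids $V_Q\cup Q^\downarrow$, and delete from $M'$ an edge of its innermost cycle that is not in $\varphi$. Repeat until the lemma returns a tree decomposition.
> 4. Output the pair $(M'+X,\,U)$.

**Proof of Theorem 3.1:** We show in turn that the algorithm is well defined and that properties 2, 3 and 1 hold.

**The algorithm is well defined.** By Lemma 5.1, the set $V_Q\cup Q^\downarrow$ is a union of at most $p+1$ connected subgraphs of $M$, all disjoint from $I$. None of them can cross the boundary of a disc returned in Step 3. So each meets at most one disc, and some disc avoids them all. The innermost cycle has an edge outside $\varphi$, because $\varphi$ is a forest. Each repetition deletes an edge, which gives the running time. At the end, $\mathrm{tw}(M'[I])\le w_j$ for every zone $I$ of type $j$.

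**Property 2.** Consider one deletion, and let $M_0$ be the component of $M$ containing its zone $I$. Every vertex of $M_0$ in the chosen disc is joined to the boundary cycle by a path of $M_0$ inside the disc. This path avoids $V_Q\cup Q^\downarrow$, so the vertex belongs to $I$. Zones contain no terminals. Hence the part of the current graph that comes from $M_0$ and lies in the disc satisfies the hypothesis of Lemma 4.2.

Take a drawing of the graph after the deletion, with at most $k$ crossings and none on $U$. In a zone of type 0, the nest has $g+1$ rings and all their edges are in $U$. In a zone of type 1, it has $2k+g+1$ rings and at most $2k$ of them contain a crossed edge. In both cases Lemma 4.2 restores the deleted edge and only removes crossings. Undoing the deletions in reverse order proves property 2.

**Property 3.** At most $|T_0|$ nodes have a terminal in their layer, and at most $|T_0|$ nodes have two or more anchored children. An anchored node that is not regular is among the $d_0$ nearest ancestors of such a node, counting the node itself. So there are at most $2|T_0|d_0$ anchored nodes that are not regular.

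If a vertex $v$ lies in the band of $Q$, then $Q$ is among the $d_0$ nearest ancestors of the deepest anchored node containing $v$. So each vertex lies in at most $d_0$ bands. A drawing with at most $k$ crossings has at most $2k$ crossed edges, and hence at most $2kd_0$ bands contain one.

Altogether fewer than $\ell$ nodes are affected, so some residue $\rho$ avoids all their levels. The pair produced for this residue satisfies property 3.

**Property 1.** A *gate* is a pair of nodes $(Q,Q')$ of one of two kinds. Either $Q$ is selected and $Q'=Q^\downarrow$, or $Q$ is unanchored and $Q'$ is any descendant $d_1$ levels below $Q$.

**Claim 6.1.** *For every gate $(Q,Q')$, some set of $O(k)$ vertices meets all paths of $M'$ from $V(M)\setminus Q$ to $Q'$.*

**Proof:** Let $I$ be the zone of $Q$, let $j$ be its type, and write $w=w_j$. There are $d_j-1=3p(w+1)+1$ nodes strictly between $Q$ and $Q'$. Each path in question has a subpath in $I$ that meets the layers of all these nodes.

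Suppose there are $a$ disjoint such subpaths, and mark one vertex on each. By (T1), there is a set $Z$ of at most $3p(w+1)$ vertices such that every component of $M'[I]-Z$ has at most $a/(3p)$ marked vertices. One of the intermediate layers avoids $Z$. Since $\varphi\subseteq M'$, this layer still has at most $p$ components. Hence all subpaths that avoid $Z$ lie in at most $p$ components of $M'[I]-Z$.

It follows that $a-|Z|\le a/3$, so $a=O(w)=O(k)$. Menger's theorem completes the proof. □

Fix such a *separator* for each gate. The *inside* of the gate $(Q,Q')$ is the union of those components of $M'$ minus its separator that meet $Q'$. The inside is contained in $Q$. Put $\lambda=\ell+d_0+d_1=O(k)$.

**Claim 6.2.** *For every node $R$ of level $i+\lambda$ there is a gate $(Q,Q')$ such that $R\subseteq Q'$ and $Q$ has level greater than $i$.*

**Proof:** Consider the ancestors of $R$ of levels $i+1,\dots,i+\ell+d_0$. If one of them is unanchored, it forms a gate with the ancestor of $R$ that lies $d_1$ levels below it. Otherwise they are all anchored, and one of the first $\ell$ is a selected node $Q$. The only anchored node $d_0$ levels below $Q$ and inside $Q$ is $Q^\downarrow$, so $R\subseteq Q^\downarrow$. □

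We now verify the hypothesis of (T2) for $M'$. Let $W\subseteq V(M)$, and call a set *heavy* if it contains more than half of $W$. If some gate has a heavy inside, choose such a gate $(Q,Q')$ with the level $i$ of $Q$ as large as possible. Otherwise let $Q$ be a heavy component of $M$, put $i=0$, and regard $Q$ as an inside with empty separator. If there is no such component, there is nothing to prove. In both cases, no gate whose first node has level greater than $i$ has a heavy inside.

Apply Lemma 5.2 to $W\cap Q$. Let $Z^*$ consist of

- the separator of the chosen gate,
- the $O(\lambda)$ vertices given by the lemma, and
- for each of the $O(1)$ nodes given by the lemma, the separator of a gate from Claim 6.2.

Then $|Z^*|=O(k)$. Let $C$ be a component of $M'-Z^*$. If $C$ is not contained in the chosen heavy inside, then it is disjoint from it, and so is not heavy. Otherwise $C\subseteq Q$. If $C$ meets one of the $O(1)$ nodes, it lies in the inside of the corresponding gate, which is not heavy. If it meets none of them, it is not heavy by Lemma 5.2. Therefore (T2) gives $\mathrm{tw}(M')=O(k)$. □

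## 7 Bounding the size of the tables

We first reduce a graph to a core of linear size with small attachments. The scheme of the proof follows [3]. The addition that matters for us is that a prescribed forest survives.

**Lemma 7.1.** *Let $D$ be embedded in $\Sigma$, let $B\subseteq V(D)$, and let $\varphi$ be a forest in $D$. In $2^{O(|B|)}\cdot n^{O(1)}$ steps one can compute a spanning subgraph $D'\supseteq\varphi$ of $D$ and a set $Y\supseteq B$ such that*

1. *$D'$ is equivalent to $D$ over $B$;*
2. *$|Y|\le2|B|$;*
3. *every component of $D'-Y$ has $O(1)$ neighbours in $Y$.*

**Proof:** We process pairs $(K,B_K)$, starting with $(D,B)$. Here $K$ is a subgraph of the current graph. The set $B_K$ contains $B\cap V(K)$ and every vertex of $K$ that is incident with an edge outside $K$. Put $b=|B_K|$. If $b$ is at most a constant $b_0$, chosen below, we stop processing this pair.

Otherwise, apply Lemma 4.1 to $K$ with $r=2g+3$ and $m=b+1$. If it returns nests, then one of their discs avoids $B_K$. Delete an edge of its innermost cycle that is not in $\varphi$. This preserves equivalence over $B$, by Lemma 4.2 applied to a drawing without crossings of the current graph glued to an arbitrary $L$.

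Repeat until a tree decomposition of width $O(\sqrt b)$ is returned. By (T1), the graph $K$ then splits into edge-disjoint subgraphs $K_1,K_2$ that share a set $Z$ of at most $c'\sqrt b$ vertices, where $c'$ is a constant. Each side has at most $2b/3$ vertices of $B_K$ outside $Z$. Recurse on both $K_i$, with $B_{K_i}=(B_K\cap V(K_i))\cup Z$.

Let $Y$ be the union of $B$ and all the sets $Z$. Each component of $D'-Y$ lies in a final subgraph $K$ and has all its neighbours in $B_K$. This proves 3.

For 2, the sizes $b_i=|B_{K_i}|$ satisfy
$$b/3\le b_i\le 2b/3+c'\sqrt b,\qquad b\le b_1+b_2\le b+2c'\sqrt b.$$
In particular, $\sqrt{b_1}+\sqrt{b_2}\ge1.39\sqrt b$. Choose $b_0\ge3(8c')^2$, large enough that $b_i<b$ whenever $b>b_0$. We claim that for $b\ge b_0/3$ the sets $Z$ produced from the pair have total size at most $b-8c'\sqrt b$. This is clear for $b\le b_0$. For larger $b$, induction bounds the total by
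$$c'\sqrt b+b+2c'\sqrt b-8c'\cdot1.39\sqrt b\ \le\ b-8c'\sqrt b.$$
Hence $|Y|\le2|B|$. The same bounds show that the recursion has $O(|B|+1)$ calls. □

**Proof of Theorem 3.2:** We make the following choices once, independently of $F$. Let $\tau$ consist of a rooted spanning tree of each component of $H$, listed in a fixed order. A thin neighbourhood of each tree is a disc. Orient its boundary and choose a starting point next to the root. Walking around the trees one after another, order the vertices of $H$ by their first visits. We call this the *tour order*.

**The code.** Given $F$, apply Lemma 7.1 with $D=H-F$, $B=T\cup V(F)$ and $\varphi=\tau-F$. We obtain $D'$ and $Y$, with $|Y|=O(m)$.

Let $\mathcal N$ be the family of neighbourhoods in $Y$ of the components of $D'-Y$. Each member has size $O(1)$. Moreover $|\mathcal N|=O(m)$. To see this, contract one component for each member and apply Euler's formula, separately to the members of size two and to those of size at least three. For $N\in\mathcal N$, let $D_N$ consist of $N$, all components with neighbourhood $N$, and their edges to $N$.

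Rename the vertices of $Y$ as $1,\dots,|Y|$ in tour order. The *code* of $F$ consists of the following data, written in these names:

- the sets $T$ and $F$, and the graph $D'[Y]$;
- the family $\mathcal N$, and the folio of $(D_N,N)$ for each $N\in\mathcal N$.

It can be computed within the stated time.

Suppose that $F$ and $F'$ have the same code. The order-preserving bijection between their sets $Y$ maps $T$ onto $T$, and therefore fixes each vertex of $T$. It also maps $F$ onto $F'$. Replacing the graphs $D_N$ one at a time by their counterparts, which have the same folios, transforms one reduced graph into the other and preserves equivalence. So $F$ and $F'$ are $T$-interchangeable.

Similarly, replace each $D_N$ by a smallest graph with the same folio. Its size is bounded, so it can be found by exhaustive search. The result is an equivalent graph of size $O(m)$. It remains to count the codes.

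**A skeleton.** Let $J_0$ be the union of the paths of $\tau$ from the vertices of $Y$ to their roots. Every component of $J_0-Y$ contains the parent of a vertex of $Y$, so there are at most $|Y|$ such components. Each of them lies in a single component of $D'-Y$. This is where we use that $D'$ contains $\tau-F$, and that $V(F)\subseteq Y$.

For each nonempty $N\in\mathcal N$, choose a component $C_N$ of $D'-Y$ with neighbourhood $N$. For each $y\in N$, choose an edge from $y$ to $C_N$. Then choose a minimal tree in $C_N$ that contains the ends in $C_N$ of these edges and all components of $J_0-Y$ lying in $C_N$. Let $J$ be the union of $J_0$, $F$, $D'[Y]$, and all the chosen edges and trees.

The graph $J$ is a subgraph of $H$, and $J[Y]=D'[Y]+F$. The tree chosen in $C_N$ is a component of $J-Y$ whose neighbourhood is exactly $N$.

A *port* is an incidence between a vertex of $J_0$ and an edge of $J$ outside $J_0$. There are $O(m)$ ports. Indeed, $J[Y]$ has $O(m)$ edges, and we chose $O(m)$ edges from $Y$ to the components $C_N$. Furthermore, after the components of $J_0-Y$ are contracted, each minimal tree has all its leaves among its prescribed vertices. So the degrees of those vertices sum to at most twice their number.

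A *bridge* is either an edge of $J$ outside $J_0$ with both ends in $J_0$, or a component of $J-V(J_0)$ together with its edges to $J_0$. The bridges partition the ports.

**Claim 7.2.** *The code of $F$ can be recovered from a description for which there are $2^{O(m)}$ possibilities.*

**Proof:** The description has three parts.

(a) Record $J_0$ as an ordered forest of rooted plane trees, with the ports drawn as extra leaves and with the orientations and starting points inherited from $\tau$. Suppress its vertices of degree two, but keep the roots, the vertices of $Y$, and one vertex of each component of $J_0-Y$. This forest has $O(m)$ vertices, so there are $2^{O(m)}$ possibilities.

(b) Record the partition of the ports into bridges. Each bridge attaches to only one tree of $J_0$, since different trees lie in different components of $H$. Remove from $\Sigma$ a thin open disc around one tree. Its ports become points on the boundary circle, in an order known from (a), and its bridges become disjoint connected graphs in the remaining surface. By Proposition 2.1, a tree with $s$ ports admits $2^{O(s)}$ partitions. Over all trees this gives $2^{O(m)}$ possibilities.

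(c) Record $O(1)$ bits for each vertex, edge and bridge above. They say which vertices are ports, which belong to $Y$ and to $T$, which bridges are single edges, and which edges belong to $F$. For a vertex or bridge lying in a chosen $C_N$, they also give the folio of $(D_N,N)$. Finally, record whether $\emptyset\in\mathcal N$ and, if so, the folio of $D_\emptyset$.

The tour order on $Y$ is the order of first visits in the forest of (a). So the description determines the names of the vertices of $Y$. It also determines $J$ up to contracting edges of $J-Y$. Hence it determines $T$, $F$ and $D'[Y]$, as well as each member of $\mathcal N$ with its folio. □

The claim shows that there are $2^{O(m)}$ codes, which completes the proof. □

## 8 The algorithm

We start with the last stage, in which the edges that may be crossed are known.

**Proof of Lemma 3.3:** Apply Theorem 3.2 to $M=G-X$ with $T=T_0$ and $m=2k+2$. It gives a graph $R$ of size $O(k)$ that is equivalent to $M-F$ over $T_0\cup V(F)$. For every pattern $P$ on $F\cup X$, the graph $G^P$ embeds in $\Sigma$ if and only if $R\cup P$ does. Let $R^+$ be $R$ with the edges of $F\cup X$ added and coloured red. We ignore isolated vertices.

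If $P$ has at most $k$ crossings, then $R\cup P$ has $O(k)$ edges. Up to isomorphism, there are only $2^{O(k)}$ graphs with $O(k)$ edges that embed in $\Sigma$. Indeed, each component is a plane tree together with a non-crossing matching of its ports, so Proposition 2.1 applies. We list these graphs by adding one edge at a time, testing embeddability, and discarding isomorphic copies. Isomorphism of coloured graphs of size $O(k)$ can be tested in $2^{O(k)}$ steps [1].

For each listed graph, try all $2^{O(k)}$ ways to choose

- a set of red edges,
- at most $k$ vertices of degree four that are incident only with red edges, and
- at each such vertex, a division of the four edge ends into two pairs.

Split each chosen vertex according to its pairs, suppress the resulting vertices of degree two, and test whether the outcome is isomorphic to $R^+$. An isomorphism defines a pattern $P$ on $F\cup X$ for which $R\cup P$ embeds. Conversely, if such a pattern exists, then $R\cup P$ is in the list and one of the choices succeeds. □

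**Proof of Theorem 3.4:** Add the edges of the input graph one at a time, maintaining a drawing with at most $k$ crossings. If some intermediate graph has no such drawing, then neither does the input. When an edge is added, let $X$ consist of this edge and one edge from each crossing of the current drawing. This gives a compression instance $(G,k,X)$, so it suffices to solve compression instances.

Apply Theorem 3.1 and process each pair $(G',U)$ in turn. Put $M'=G'-X$. Call $F\subseteq E(M')\setminus U$ a *solution* if $|F|\le2k$ and there is a pattern $P$ on $F\cup X$ with at most $k$ crossings such that $(G')^P$ embeds in $\Sigma$.

If $G$ has a drawing with at most $k$ crossings, then some pair has a solution, by property 3. Conversely, given a solution and its pattern $P$, property 2 shows that $G^{P'}$ embeds for some sub-pattern $P'$ of $P$. We find it by trying all $2^k$ sub-patterns. It remains to find a solution when one exists.

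**The tables.** By (T3), compute a rooted tree decomposition of $M'$ of width $O(k)$, with $O(n)$ nodes, each having at most two children. Assign each edge to one node whose bag contains both of its ends. By Euler's formula, each node receives $O(k)$ edges.

For a node $t$, let $M_t$ consist of the vertices in the bags of the subtree of $t$ and the edges assigned to that subtree. Let $T_t$ be the union of the bag of $t$ and $T_0\cap V(M_t)$. Then $|T_t|=O(k)$, and every edge of $G'$ incident with a vertex of $M_t-T_t$ belongs to $M_t$.

We compute tables $\mathcal F_t$ from the leaves upwards. A *candidate* at $t$ is a set of at most $2k$ edges formed by one member of the table of each child, together with some edges outside $U$ that are assigned to $t$. Compute the codes of the candidates by Theorem 3.2, with $H=M_t$, $T=T_t$ and $m=\max\{2k,|T_t|\}$. Let $\mathcal F_t$ contain one candidate for each code that occurs. Each table has $2^{O(k)}$ members, and all tables are computed in $2^{O(k)}\cdot n^{O(1)}$ steps.

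**Claim 8.1.** *For every node $t$ and every solution $F$, there is $F_t\in\mathcal F_t$ such that $(F\setminus E(M_t))\cup F_t$ is a solution.*

**Proof:** Apply the claim inductively to each child of $t$. This changes $F$ only within $E(M_t)$, and afterwards $F^\circ=F\cap E(M_t)$ is a candidate at $t$. Let $F_t$ be the member of $\mathcal F_t$ with the same code, and let $\pi$ witness that $F^\circ$ and $F_t$ are $T_t$-interchangeable.

Let $P$ be a pattern showing that $F$ is a solution. Write $(G')^P=(M_t-F^\circ)\cup L$, where $L$ consists of $P$ and the part of $G'-(F\cup X)$ outside $M_t$. The two graphs meet only in $T_t\cup V(F^\circ)$.

Rename these vertices of $L$ according to $\pi$, obtaining $L'$. Since $\pi$ fixes $T_t$ and maps $F^\circ$ onto $F_t$, this turns $P$ into an isomorphic pattern $P'$ on $(F\setminus F^\circ)\cup F_t\cup X$. Moreover, $(G')^{P'}=(M_t-F_t)\cup L'$, and this graph embeds in $\Sigma$ by equivalence. Finally, $F_t$ avoids $U$ and $|F_t|=|F^\circ|$. □

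By the claim, the table of the root contains a solution whenever one exists. We test each of its $2^{O(k)}$ members by Lemma 3.3. □

**Proof of Corollary 3.5:** Use Theorem 3.4 to find any drawing with at most $k$ crossings, and form $X$ by taking one edge from each crossing. Then run the compression step once, with three changes.

- The pattern of a solution must obey the rule.
- The code of $F$ also records the colours of its edges. This multiplies the number of codes by $2^{O(k)}$.
- In Lemma 3.3, we also enumerate the colours of the red edges, and we test the rule.

Claim 8.1 replaces a pattern by an isomorphic coloured pattern. All other operations on drawings only pass to sub-patterns, or add or remove uncrossed edges. So the rule is preserved throughout. □

## 9 Conclusions and open problems

Drawings with at most $k$ crossings in a fixed surface can be found in $2^{O(k)}\cdot n^{O(1)}$ steps. The table bound behind this result, Theorem 3.2, requires neither a special decomposition nor any control over the position of the separators. We expect it to apply to other problems that modify $O(k)$ places of an embedded graph.

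We have not optimized the polynomial factor. It would be interesting to obtain $2^{O(k)}\cdot n$ steps, which would improve on [21] in every range of $k$ and $n$. Our constants also grow quickly with the Euler genus $g$, and we do not obtain a bound of the form $2^{O(k+g)}\cdot n^{O(1)}$.

Finally, we prove no lower bound. The planarization of a drawing has separators of square-root size, which suggests asking for an algorithm running in $2^{o(k)}\cdot n^{O(1)}$ steps. Our tables list all ways in which the crossed edges can sit in the graph, so such an algorithm would need a different idea.
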